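\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G_h}
\newcommand{\cT}{\mathcal T_h}
\newcommand{\cD}{\mathcal D}
\newcommand{\dE}{d_{\mathcal E}}
\newcommand{\sG}{\mathsf G}
\newcommand{\sS}{\mathsf S}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\ds}{devsym}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The exact order of higher-order methods for the $p$-Laplacian]
{Sharp regularity and the exact convergence order of higher-order
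Local Discontinuous Galerkin approximations for the $p$-Laplace system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the convergence order of Local Discontinuous Galerkin (LDG) and
conforming approximations of degree $k\ge2$ for the $p$-Laplace system with
$p>2$ in two and three dimensions. For right-hand sides in $BV\cap L^\infty$,
and with no assumption on the solution, the error in the natural distance is of
order $1+\frac1{2(p-1)}$. This order cannot be improved, even for smooth data.
The main step is a sharp Besov regularity theorem beyond the natural regularity
$F(\nabla u)\in W^{1,2}$.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the approximation, by methods of higher order, of the system
\begin{equation}\label{eq:pde}
 -\divo\cA(\nabla u)=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
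Here $\Omega\subset\R^n$ is a bounded Lipschitz polytope, $u\colon\Omega\to\R^d$
with $d\ge1$, and
\[
 \cA(P):=|P|^{p-2}P,\qquad F(P):=|P|^{\frac{p-2}2}P,\qquad p\in(2,\infty).
\]
Errors are measured in the natural distance $\|F(\nabla u)-F(\nabla u_h)\|_2$.

Conforming finite elements converge with order one in this distance
(cf.~\cite{BL,EL,DR}). For LDG methods the first estimates were sub-optimal
(cf.~\cite{DKRT}). Kaltenbach and R\r{u}\v{z}i\v{c}ka \cite{KR} then obtained
order one by means of a shifted numerical flux, and quasi-optimal DG schemes
were constructed in \cite{BGKR}. Order one rests on the natural regularity
$F(\nabla u)\in W^{1,2}$. It is optimal for linear ansatz functions, but the
bound does not improve with the polynomial degree. Higher orders can be proved
if smoothness of the solution and of its flux is assumed (cf.~\cite{DD}).
However, smooth data do not produce smooth solutions, because the system
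degenerates where $\nabla u=0$. To the best of our knowledge, it was not known
whether higher-order methods are guaranteed to beat order one for smooth data,
and by how much.

We answer this question for $n\in\{2,3\}$. Put
\[
 s_p:=\frac{p'+1}2=1+\frac1{2(p-1)} .
\]
For $f\in BV(\Omega)\cap L^\infty(\Omega)$ and every degree $k\ge2$, the
discrete gradient $L_h$ of the LDG scheme of \cite{KR}, or of the conforming
method, satisfies (cf.~Theorem~\ref{thm:error})
\begin{equation}\label{eq:rate}
 \|F(\nabla u)-F(L_h)\|_2\le c\,h^{s_p},\qquad
 \|\nabla u-L_h\|_p\le c\,h^{\frac1p+\frac1{p-1}} .
\end{equation}
On boxes this holds for all shape-regular meshes. On arbitrary Lipschitz
polytopes it holds for graded meshes with $O(h^{-n})$ elements. Both exponents
are optimal for every $k\ge2$, even for $f\in C_c^\infty(\Omega)$
(cf.~Theorem~\ref{thm:sharp}).

Behind \eqref{eq:rate} is a regularity theorem. For the same $n$ and $f$
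(cf.~Theorem~\ref{thm:reg}, Corollary~\ref{cor:besov}),
\begin{equation}\label{eq:besov}
 F(\nabla u)\in B^{s_p}_{2,\infty,\mathrm{loc}}(\Omega),\qquad
 \nabla u\in B^{\frac1p+\frac1{p-1}}_{p,\infty,\mathrm{loc}}(\Omega).
\end{equation}
The classical exponents are $1$ and $2/p$ (cf.~\cite{Uh,Si}). The new ones are
exactly those of the function $|x_1|^{p'}$. Thus \eqref{eq:besov} is an integral
counterpart of the $C^{p'}$-conjecture, which was proved for a single equation
in the plane in \cite{ATU}. Our proof does not use that conjecture, and it
covers three dimensions and systems. Earlier Besov estimates include
\cite{DDHSW,BDW}. For $p$ close to $2$, Calder\'on--Zygmund arguments give
$W^{2,q}$-estimates (cf.~\cite{MRS,ISSV}).

The proof combines three facts.
\begin{itemize}
\item The set $\{|\nabla u|\le\lambda\}$ carries only the amount $O(\lambda)$ of
the energy $|\nabla F(\nabla u)|^2$. This is an endpoint form of the weighted
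estimates of Damascelli and Sciunzi \cite{DS}.
\item Every $p$-harmonic map $v$ satisfies
$|\nabla v|^{p/q-1}\nabla v\in W^{1,q}_{\mathrm{loc}}$ for some $q>p'+1$. This
is the central point. We derive it from a pointwise div--curl inequality,
related to those in \cite{DPZZ,Sa}, and from Bojarski's Neumann series argument
\cite{Bo}. The singular integral is estimated by the heat-extension bound of
\cite{NV,Hy}, which was used for a related purpose in \cite{ISSV}.
\item A stopping-time argument, in the spirit of the regularity scale of
\cite{CN}, joins the two facts without loss in the exponent.
\end{itemize}
For $n\ge4$ we obtain an exponent larger than one, but we do not claim that it
is sharp. The case $p<2$, general N-functions, and meshes adapted to the
critical set of $u$ are not treated.

\textit{Outline:} Section~\ref{sec:prelim} fixes the notation, and
Section~\ref{sec:ldg} states the schemes. Section~\ref{sec:reg} contains the
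regularity theory, and Section~\ref{sec:err} the error estimates.
Section~\ref{sec:sharp} proves their optimality. Known results that we use are
stated in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Function spaces}
We write $a\lesssim b$ if $a\le c\,b$, and $a\sim b$ if $a\lesssim b\lesssim a$.
In Section~\ref{sec:reg}, constants depend only on $n,d,p$ and on indicated
parameters. The mean value over $U$ is $\mean{g}_U$, and $(\cdot,\cdot)$ is the
$L^2(\Omega)$ product. For a cube $Q$, the concentric cube with $t$ times its
side is $tQ$. We put $\Delta_yg:=g(\cdot+y)-g$. For $0<s<2$, we say that
$g\in L^t_{\mathrm{loc}}$ belongs to $B^s_{t,\infty,\mathrm{loc}}$ if
$\|\Delta_y^2g\|_{L^t(U)}\le c_U|y|^s$ for every relatively compact $U$ and all
small $y$. The total variation measure of $f$ is $|Df|$, and
$\|f\|_*:=\|f\|_\infty+|Df|(\Omega)$.

\subsection{Basic properties of the nonlinear operator}
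For $a\ge0$ let $\varphi_a$ be the shifted N-function with
$\varphi_a'(t)=(a+t)^{p-2}t$, and let $\varphi_a^*$ be its conjugate. Uniformly
in $a,t\ge0$ and $P,P'\in\R^{d\times n}$ (cf.~\cite{DE,KR}),
\begin{gather}
 \varphi_a(t)\sim a^{p-2}t^2+t^p,\qquad
 \varphi_a^*(t)\lesssim\min\{a^{2-p}t^2,t^{p'}\},\label{eq:phi}\\
 \begin{aligned}
 (\cA(P)-\cA(P')):(P-P')&\sim|F(P)-F(P')|^2\sim\varphi_{|P|}(|P-P'|)\\
 &\sim\varphi^*_{|P|}(|\cA(P)-\cA(P')|).
 \end{aligned}\label{eq:hammer}
\end{gather}
Young's inequality $st\le\varepsilon\varphi_a(s)+c_\varepsilon\varphi_a^*(t)$
holds uniformly in $a$, and so does its version with $\varepsilon$ and
$c_\varepsilon$ interchanged.

A \textbf{local solution} in an open set $U$ is a map $u\in W^{1,p}(U)^d$ that
solves the differential equation in \eqref{eq:pde} weakly in $U$. It is
\textbf{$p$-harmonic} if $f=0$. Local solutions are preserved by the scaling
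\begin{equation}\label{eq:scale}
 \tilde u(x)=(ra)^{-1}u(x_0+rx),\qquad \tilde f(x)=r\,a^{1-p}f(x_0+rx).
\end{equation}

One local quantity will control both the regularity and the discretization error:
\begin{equation}\label{eq:eta}
\begin{aligned}
 \eta(U):=\inf\int_U\ &\varphi_{|P|}(|\nabla u-\nabla\pi|)
 +\varphi^*_{|P|}(|\cA(\nabla u)-X|)\\
 &+|F(\nabla u)-Y|^2+\big(|\nabla u-P|-\tfrac12|P|\big)_+^p\,dx .
\end{aligned}
\end{equation}
The infimum is over constant matrices $P$, polynomials $\pi$ of degree at most
two, and affine matrix fields $X,Y$. The last term measures how far $|P|$ is
from being an admissible shift on $U$.

\begin{lemma}\label{lem:eta}
\begin{itemize}
\item[(i)] $\eta(U)\lesssim\int_U|F(\nabla u)-\mean{F(\nabla u)}_U|^2\,dx
\le\int_U|\nabla u|^p\,dx$.
\item[(ii)] If sets $U_j\subset U$ overlap at most $M$ times, then
$\sum_j\eta(U_j)\le M\eta(U)$.
\item[(iii)] The scaling \eqref{eq:scale} divides $\eta$ by $a^pr^n$.
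\end{itemize}
\end{lemma}

\begin{proof}
For (i), choose $P$ with $F(P)=\mean{F(\nabla u)}_U$, take $\nabla\pi=P$,
$X=\cA(P)$, $Y=F(P)$, and use \eqref{eq:phi}, \eqref{eq:hammer}. For (ii), use
the same competitors on all $U_j$. Assertion (iii) follows from homogeneity.
\end{proof}

\subsection{DG spaces, jumps and averages}
Let $\cT$ be a conforming triangulation of $\Omega$ into closed simplices $K$
with diameters $h_K$ and chunkiness at most $\omega_0$. The patch $S_K$ is the
union of the simplices that meet $K$. To each face $\gamma$ we assign a number
$h_\gamma\sim\operatorname{diam}\gamma$.

The spaces $U_h^k$ and $X_h^k$ consist of the vector-valued and matrix-valued
element-wise polynomials of degree at most $k$. The $L^2$-projection onto
$X_h^j$ is $\Pi_h^j$. On an interior face, $\{w\}:=\frac12(w^++w^-)$ and
$\jump{w\otimes\mathsf n}:=w^+\otimes\mathsf n^++w^-\otimes\mathsf n^-$. On a
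boundary face, $\{w\}:=w$ and $\jump{w\otimes\mathsf n}:=w\otimes\mathsf n$. The
DG gradient $\cG\colon U_h^k\to X_h^k$ is defined, for all $X_h\in X_h^k$, by
\begin{equation}\label{eq:G}
\begin{aligned}
 (\cG w_h,X_h)&:=(\nabla_hw_h,X_h)
 -\sum_\gamma\int_\gamma\jump{w_h\otimes\mathsf n}:\{X_h\}\,ds\\
 &\phantom{:}=-(w_h,\divo_hX_h)+\sum_{\gamma\not\subset\partial\Omega}
 \int_\gamma\{w_h\}\cdot\jump{X_h\mathsf n}\,ds .
\end{aligned}
\end{equation}
On $V_h^k:=U_h^k\cap W^{1,p}_0(\Omega)^d$ we have $\cG=\nabla$.

\section{Fluxes and LDG formulation}\label{sec:ldg}

Let $\alpha>0$ and $\cA_b(P):=(b+|P|)^{p-2}P$. For $u_h\in U_h^k$ put
$L_h:=\cG u_h$ and $b_\gamma:=\{|\Pi_h^0L_h|\}$. The numerical flux of \cite{KR}
for $\cA(\nabla u)$ is
\[
 \{\Pi_h^k\cA(L_h)\}-\alpha\,\cA_{b_\gamma}\big(h_\gamma^{-1}\jump{u_h\otimes\mathsf n}\big).
\]
It leads to the \textbf{primal formulation}: find $u_h\in U_h^k$ such that, for
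all $z_h\in U_h^k$,
\begin{equation}\label{eq:ldg}
 (\cA(L_h),\cG z_h)+\alpha\sum_\gamma\int_\gamma
 \cA_{b_\gamma}\big(h_\gamma^{-1}\jump{u_h\otimes\mathsf n}\big):
 \jump{z_h\otimes\mathsf n}\,ds=(f,z_h).
\end{equation}
On quasi-uniform meshes one may take $h_\gamma=h$, which is the scheme of
\cite{KR}. The \textbf{conforming method} is \eqref{eq:ldg} with $V_h^k$ in
place of $U_h^k$. We measure jumps by
\[
 m_h(u_h):=\sum_\gamma h_\gamma\int_\gamma
 \varphi_{b_\gamma}\big(h_\gamma^{-1}|\jump{u_h\otimes\mathsf n}|\big)\,ds .
\]
For $z_h=u_h$, the left-hand side of \eqref{eq:ldg} is at least
$\|L_h\|_p^p+\alpha\sum_\gamma h_\gamma^{1-p}\|\jump{u_h\otimes\mathsf n}\|_{p,\gamma}^p$.
This is the $p$-th power of a norm on $U_h^k$, so Brouwer's theorem provides a
solution. Our estimates hold for every solution.

\section{Sharp regularity}\label{sec:reg}

In this section $n\ge2$ is arbitrary. We call a local solution $u$ in $5Q_0$
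\textbf{normalized} if $Q_0$ is a cube of side one and
\begin{equation}\label{eq:norm}
 \mean{|\nabla u|^p}_{5Q_0}\le1,\qquad\|f\|_\infty\le1,\qquad
 N:=1+|Df|(5Q_0)<\infty .
\end{equation}

\subsection{The energy where the gradient is small}

\begin{lemma}\label{lem:level}
Let $u$ be normalized. Then $F(\nabla u)\in W^{1,2}_{\mathrm{loc}}(5Q_0)$. The
measure $d\mu:=|\nabla F(\nabla u)|^2dx$ satisfies, for all $t<5$ and $\lambda>0$,
\begin{equation}\label{eq:level}
 \mu\big(tQ_0\cap\{|\nabla u|\le\lambda\}\big)\le c_t\,N\min\{1,\lambda\}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:holder}, $\nabla u$ is continuous and locally bounded by a
constant. Let $\zeta\ge0$ be a cut-off function in $5Q_0$ with $\zeta=1$ on
$tQ_0$. Near its support we have $|\Delta_yu|\lesssim|y|$ and
$|\Delta_y\cA(\nabla u)|\lesssim|\Delta_yF(\nabla u)|$. Testing with
$\Delta_{-y}(\zeta^2\Delta_yu)$ gives
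\[
 \int\zeta^2|\Delta_yF(\nabla u)|^2\lesssim
 |y|\int\zeta|\Delta_yF(\nabla u)|+|y|\int\zeta^2|\Delta_yf| .
\]
Hence $\mu(tQ_0)\le c_tN$ for all $t<5$.

Put $w:=|\nabla u|$. It follows that $\cA(\nabla u)\in W^{1,2}_{\mathrm{loc}}$
and $u\in W^{2,2}_{\mathrm{loc}}(\{w>0\})$. On $\{w>0\}$ we have
$|\nabla F(\nabla u)|^2\sim w^{p-2}|\nabla^2u|^2$, and $\mu(\{w=0\})=0$. The
equation $-\divo\partial_j\cA(\nabla u)=\partial_jf$ may be tested with
continuous, compactly supported $W^{1,2}$-functions. For $2\varepsilon<\lambda$
let
\[
 \chi_\varepsilon(s):=\min\{1,(s-\varepsilon)_+/\varepsilon\},\qquad
 g(s):=\chi_\varepsilon(s)\min\{1,\lambda/s\},\qquad
 \psi_j:=\zeta\,g(w)\,\partial_ju .
\]
Then $|\psi_j|\le\lambda\zeta$. With
$\mathsf A:=I+(p-2)w^{-2}(\nabla u)^\top\nabla u$, a direct computation gives
\begin{align*}
 \sum_j\partial_j\cA(\nabla u):\nabla\psi_j
 &=\zeta w^{p-2}\Big[g(w)\big(|\nabla^2u|^2+(p-2)|\nabla w|^2\big)
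 +wg'(w)\,\mathsf A\nabla w\cdot\nabla w\Big]\\
 &\quad+w^{p-1}g(w)\,\mathsf A\nabla w\cdot\nabla\zeta .
\end{align*}
We have $sg'(s)\ge-g(s)$, $0\le\mathsf A\le(p-1)I$ and
$|\nabla w|\le|\nabla^2u|$. So the bracket is non-negative. It is at least
$|\nabla^2u|^2$ a.e.\ on $\{2\varepsilon<w\le\lambda\}$. The last term is bounded
by $c\lambda|\nabla F(\nabla u)||\nabla\zeta|$. Therefore
\[
 \mu\big(tQ_0\cap\{2\varepsilon<w\le\lambda\}\big)
 \le c_t\lambda\big(|Df|(5Q_0)+N^{1/2}\big).
\]
Letting $\varepsilon\to0$ proves \eqref{eq:level}.
\end{proof}

\subsection{Higher integrability for $p$-harmonic maps}
For $q\ge2$ put
\[
 \Phi_q(P):=|P|^{p/q-1}P .
\]
Then $\Phi_2=F$ and $|\Phi_q(P)|^q=|P|^p$.

Let $\ds$ denote the trace-free symmetric part of an $n\times n$ matrix. For a
field $W$ with rows $W^1,\dots,W^d\in\R^n$ define
\[
 \sS W:=(\ds\nabla W^i)_i,\qquad \sG W:=(\theta,\omega),\qquad
 \theta^i:=\divo W^i,\quad\omega^i_{jl}:=\partial_jW^i_l-\partial_lW^i_j .
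\]
The values of $\sS W$ carry the Frobenius norm. The space $\mathbb E$ of pairs
$(\theta,\omega)$, with $\omega^i$ skew-symmetric, carries the Hilbert norm
\[
 |(\theta,\omega)|^2:=\tfrac{n-1}n\sum_i|\theta^i|^2+\tfrac14\sum_{i,j,l}|\omega^i_{jl}|^2 .
\]
Note that $|\nabla W|\lesssim|\sS W|+|\sG W|$.

\begin{lemma}\label{lem:point}
Let $v$ be $p$-harmonic, $m:=p/q$ and $V:=\Phi_q(\nabla v)$. Then, a.e.\ on
$\{\nabla v\ne0\}$,
\[
 |\sG V|\le\kappa(q)\,|\sS V|,\qquad
 \kappa(q):=\frac{\max\{|p-1-m|,\,|m-1|\}}{m+\min\{1,\frac{p-1}{n-1}\}} .
\]
\end{lemma}

\begin{proof}
Put $w:=|\nabla v|$, $g:=\nabla w$, $\nu^i:=\nabla v^i/w$ and
$H^i:=\nabla^2v^i$. Then $\sum_i|\nu^i|^2=1$ and $g=\sum_iH^i\nu^i$. The equation
reads $\operatorname{tr}H^i=-(p-2)\,\nu^i\cdot g$, and
\[
 w^{1-m}\partial_jV^i_l=H^i_{jl}+(m-1)g_j\nu^i_l .
\]
Hence $w^{1-m}\theta^i=-(p-1-m)\,\nu^i\cdot g$ and
$w^{1-m}\omega^i_{jl}=(m-1)(g_j\nu^i_l-g_l\nu^i_j)$. We may assume $g\ne0$. Let
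\[
 t:=|g|^{-2}\sum_i(\nu^i\cdot g)^2\in[0,1],\qquad
 y:=\tfrac{n-1}n\,t,\qquad z:=\tfrac12(1-t).
\]
Then
\begin{equation}\label{eq:upper}
 w^{2-2m}|\sG V|^2=\big((p-1-m)^2y+(m-1)^2z\big)|g|^2 .
\end{equation}
The tensor $B^i:=\ds(g\otimes\nu^i)$ satisfies
$|B|^2=(\frac12+(\frac12-\frac1n)t)|g|^2=(y+z)|g|^2$. Moreover,
$\sum_iH^i:B^i=(1+\frac{p-2}nt)|g|^2$. Since $1=\frac n{n-1}y+2z$, we obtain
\[
 w^{1-m}\,\sS V:B=\sum_iH^i:B^i+(m-1)|B|^2
 =\Big(\big(m+\tfrac{p-1}{n-1}\big)y+(m+1)z\Big)|g|^2 .
\]
The Cauchy--Schwarz inequality now gives
\[
 w^{1-m}|\sS V|\ge\big(m+\min\{1,\tfrac{p-1}{n-1}\}\big)(y+z)^{1/2}|g| .
\]
Comparing this with \eqref{eq:upper} proves the assertion.
\end{proof}

Let $T$ be the Fourier multiplier on $\mathbb E$-valued functions that acts, for
each $i$, by the symbol
\[
 (\theta^i,\omega^i)\longmapsto|\xi|^{-2}\,
 \ds\Big(\xi_j\xi_l\,\theta^i+\sum_r\xi_j\xi_r\,\omega^i_{rl}\Big)_{j,l} .
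\]
Since $\Delta W^i_l=\partial_l\theta^i+\sum_r\partial_r\omega^i_{rl}$, we have
$\sS W=T\sG W$ for all $W\in W^{1,2}(\R^n)^{d\times n}$.

\begin{lemma}\label{lem:T}
For $2\le q\le6$,
\[
 \|T\|_{L^q\to L^q}\le\Big(5\sqrt{\tfrac{n+8}2}\Big)^{\frac{3(q-2)}{2q}} .
\]
\end{lemma}

\begin{proof}
All maps below act separately on each index $i$, which we omit. By rotation
invariance it suffices to estimate the symbol at $\xi=e_1$. There its value has
squared norm
$\frac{n-1}n|\theta|^2+\frac12\sum_l|\omega_{1l}|^2\le|(\theta,\omega)|^2$. Thus
$\|T\|_{L^2\to L^2}\le1$.

For $q=6$ we use Lemma~\ref{lem:heat}. Write an element of $\mathbb E^n$ as
$(a,\tau)=(a_j,\tau_{jrl})$, where $\tau$ is skew-symmetric in $r,l$. Its squared
norm is $\frac{n-1}n|a|^2+\frac14|\tau|^2$. The multiplier $T$ belongs to the map
\[
 \mathcal M(a,\tau)_r:=\ds(e_r\otimes a)+\ds(\tau_{jrl})_{j,l},\qquad r=1,\dots,n .
\]
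For the first part,
\[
 \sum_r|\ds(e_r\otimes a)|^2=\big(\tfrac{n+1}2-\tfrac1n\big)|a|^2
 =\tfrac{n+2}2\cdot\tfrac{n-1}n|a|^2 .
\]
For the second part, we use
\[
 0\le\sum_{j,r,l}(\tau_{jrl}+\tau_{rlj}+\tau_{ljr})^2
 =3|\tau|^2-6\sum_{j,r,l}\tau_{jrl}\tau_{lrj}
\]
and obtain
\[
 \sum_r|\ds(\tau_{jrl})_{j,l}|^2
 \le\tfrac12\Big(|\tau|^2+\sum_{j,r,l}\tau_{jrl}\tau_{lrj}\Big)\le3\cdot\tfrac14|\tau|^2 .
\]
Hence $\|\mathcal M\|^2\le\frac{n+2}2+3$, and
$\|T\|_{L^6\to L^6}\le5\sqrt{(n+8)/2}$. Both bounds hold for complex-valued
functions, by treating real and imaginary parts as additional rows. The
Riesz--Thorin theorem completes the proof.
\end{proof}

\begin{lemma}\label{lem:q}
There exist $\sigma\in(0,\frac1{p-1}]$ and $q\in(2+\sigma,2p')$ such that
\[
 \kappa(q)<1\qquad\text{and}\qquad\kappa(q)\,\|T\|_{L^q\to L^q}<1 .
\]
If $n\le3$, one can take $\sigma=\frac1{p-1}$.
\end{lemma}

\begin{proof}
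The function $\kappa$ and the bound of Lemma~\ref{lem:T} are continuous in $q$.
At $q=2$ the bound equals one and $\kappa(2)<\frac{p-2}p$. This proves the first
assertion.

Let $n\le3$, so that $5\sqrt{(n+8)/2}<12$. By continuity it suffices to consider
$q_*:=2+\frac1{p-1}$, which is less than $2p'$. There
$\frac{3(q_*-2)}{2q_*}=\frac3{2(2p-1)}$, so we have to show that
\begin{equation}\label{eq:num}
 \psi(p):=(2p-1)\log\frac1{\kappa(q_*)}>\tfrac32\log12 .
\end{equation}
At $q_*$ we have $m=\frac{p(p-1)}{2p-1}$ and
$p-1-m=\frac{(p-1)^2}{2p-1}\ge|m-1|$.

If $p\ge n$, then $\kappa(q_*)=\frac{(p-1)^2}{p^2+p-1}\le(\frac{p-1}p)^2$. Since
$\log\frac p{p-1}\ge\frac2{2p-1}$, we get $\psi(p)\ge4>\frac32\log12$.

If $n=3$ and $2\le p\le3$, then $\kappa(q_*)=\frac{2p-2}{4p-1}$. On this interval
\[
 \psi'(p)=2\log\frac{4p-1}{2p-2}-\frac{3(2p-1)}{(4p-1)(p-1)}
 \ge2\log\tfrac{11}4-\tfrac32>0 .
\]
Hence $\psi(p)\ge\psi(2)=\frac32\log\frac{49}4>\frac32\log12$.
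\end{proof}

From now on $\sigma$ and $q$ are those of Lemma~\ref{lem:q}, with
$\sigma=\frac1{p-1}$ if $n\le3$.

\begin{proposition}\label{prop:harm}
Let $Q$ be a cube of side $\rho$, and let $v$ be $p$-harmonic in $5Q$. Then
$\Phi_q(\nabla v)\in W^{1,q}(4Q)$, and
\[
 \rho^q\int_{4Q}|\nabla\Phi_q(\nabla v)|^q\,dx\lesssim\int_{5Q}|\nabla v|^p\,dx .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:scale} we may assume that $v$ is normalized. Put
$V:=\Phi_q(\nabla v)$, $w:=|\nabla v|$ and $m:=p/q$. Since $2<q<2p'$, we have
$0<p-2m<1$. With $\chi_\varepsilon$ as in the proof of Lemma~\ref{lem:level},
\[
 |\nabla(\chi_\varepsilon(w)V)|^2\lesssim w^{2m-p}|\nabla F(\nabla v)|^2\,1_{\{w>0\}} .
\]
Summing \eqref{eq:level} over dyadic values of $\lambda$ shows that the
right-hand side is locally integrable. Thus $V\in W^{1,2}_{\mathrm{loc}}(5Q)$,
and $\nabla V=0$ a.e.\ on $\{w=0\}$. By Lemma~\ref{lem:point} there is a
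measurable field $\mathsf M$ of linear maps, with norm at most $\kappa(q)$, such
that $\sG V=\mathsf M\,\sS V$ a.e. We extend $\mathsf M$ by zero.

Let $\zeta$ be a cut-off function with $\zeta=1$ on $4Q$ and support in
$\frac92Q$, and put $G:=\sG(\zeta V)\in L^2(\R^n)$. Since $TG=\sS(\zeta V)$, the
product rule yields
\[
 G-\mathsf MTG=R,\qquad|R|\lesssim|V||\nabla\zeta| .
\]
By Lemma~\ref{lem:holder}, $R$ is bounded in $L^2\cap L^q$. By
Lemmas~\ref{lem:T} and~\ref{lem:q}, $\mathsf MT$ is a strict contraction on both
$L^2$ and $L^q$. Hence $G=\sum_{j\ge0}(\mathsf MT)^jR$, and the series converges
in both spaces. We conclude that
$\|\nabla(\zeta V)\|_q\lesssim\|G\|_q+\|TG\|_q\lesssim1$.
\end{proof}

\subsection{Regular and singular cubes}
Let $u$ be normalized. For $\rho=2^{-j}\le1$, let $\cD_\rho$ be the set of dyadic
subcubes of $Q_0$ with side $\rho$. We call $Q\in\cD_\rho$ \textbf{regular} if
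\[
 \osc_{3Q}\nabla u\le\tfrac12\inf_{3Q}|\nabla u|\qquad\text{and}\qquad
 \inf_{3Q}|\nabla u|^{p-1}\ge\rho ,
\]
and \textbf{singular} otherwise. Dyadic subcubes of regular cubes are regular.

Put $\Lambda(Q):=\mean{|\nabla u|^p}_{5Q}^{1/p}$. A singular cube
$Q\in\cD_\rho$ is \textbf{high} if $\Lambda(Q)^{p-1}>2^p\rho$, and \textbf{low}
otherwise. We give it the weight
\[
 e(Q):=\int_{5Q}|\nabla u|^p\,dx\quad\text{if $Q$ is high},\qquad
 e(Q):=\rho^2\mu(4Q)\quad\text{if $Q$ is low}.
\]

\begin{lemma}\label{lem:high}
Let $Q$ be a high singular cube and $t\in\{2,q\}$. Then, for every
$\Xi\in\R^{d\times n}$,
\[
 \int_{5Q}|\nabla u|^p\,dx\lesssim\int_{5Q}|\Phi_t(\nabla u)-\Xi|^t\,dx .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:scale} with $r=\rho$ and $a=\Lambda(Q)$. Then
$\mean{|\Phi_t(\nabla\tilde u)|^t}_{5\tilde Q}=1$ and $\|\tilde f\|_\infty\le1$.
By Lemma~\ref{lem:holder}, $\Phi_t(\nabla\tilde u)$ has a fixed bound and a fixed
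modulus of continuity on $4\tilde Q$. Suppose that
$\mean{|\Phi_t(\nabla\tilde u)-\Phi_t(P)|^t}_{5\tilde Q}\le\varepsilon$ for some
$P$. If $\varepsilon=\varepsilon(n,d,p)$ is small, it follows that
\[
 \big||P|-1\big|\le\tfrac1{10},\qquad
 \sup_{3\tilde Q}|\nabla\tilde u-P|\le\tfrac1{10}.
\]
Then $\osc_{3Q}\nabla u\le\frac15\Lambda(Q)$ and
$\inf_{3Q}|\nabla u|\ge\frac45\Lambda(Q)$. Since $\Lambda(Q)^{p-1}>2^p\rho$, the
cube $Q$ would be regular. This contradiction proves the assertion, because
$\Phi_t$ is surjective.
\end{proof}

\begin{proposition}\label{prop:sing}
For all $\rho=2^{-j}\le1$,
\[
 \sum_{Q\in\cD_\rho\ \mathrm{singular}}e(Q)\lesssim N\rho^{2+\sigma} .
\]
\end{proposition}

\begin{proof}
Let $L\ge2^p$. If $\Lambda(Q)^{p-1}\le L\rho$, then
$|\nabla u|\lesssim(L\rho)^{1/(p-1)}$ on $4Q$ by Lemma~\ref{lem:holder}. Thus
Lemma~\ref{lem:level} and bounded overlap give
\begin{equation}\label{eq:low}
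 \sum_{Q\in\cD_\rho,\ \Lambda(Q)^{p-1}\le L\rho}\mu(4Q)\lesssim N(L\rho)^{\frac1{p-1}} .
\end{equation}
With $L=2^p$ this settles the low cubes.

Let $b(\rho)$ be the sum of $e(Q)$ over the high cubes in $\cD_\rho$, and let
$\vartheta\le\frac12$ be a power of two. A high cube $Q'\in\cD_{\vartheta\rho}$
has a singular ancestor $Q\in\cD_\rho$, and $5Q'\subset4Q$. There are two cases.

\emph{Case 1: $\Lambda(Q)^{p-1}\le L\rho$.} Lemma~\ref{lem:high} with $t=2$ and
Poincar\'e's inequality give $e(Q')\lesssim\rho^2\mu(5Q')$. By \eqref{eq:low},
all these cubes together contribute at most $c_LN\rho^{2+\sigma}$ to
$b(\vartheta\rho)$.

\emph{Case 2: $\Lambda(Q)^{p-1}>L\rho$.} Then $Q$ is high. Let $v$ be the
$p$-harmonic map in $5Q$ with the boundary values of $u$. By minimality,
$\int_{5Q}|\nabla v|^p\le e(Q)$. Testing both equations with $u-v$ gives
\[
 \int_{5Q}|\nabla u-\nabla v|^p\,dx\lesssim\rho^{p'}|5Q|\le L^{-p'}e(Q).
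\]
Since $\Phi_q$ is continuous and homogeneous, for every $\varepsilon>0$ we have
\[
 |\Phi_q(P)-\Phi_q(P')|^q\le\varepsilon|P|^p+c_\varepsilon|P-P'|^p .
\]
We apply Lemma~\ref{lem:high} with $t=q$ and $\Xi=\mean{\Phi_q(\nabla v)}_{5Q'}$,
then Poincar\'e's inequality, and then Proposition~\ref{prop:harm}. This yields
\begin{align*}
 \sum_{Q'\subset Q\ \mathrm{high}}e(Q')
 &\lesssim(\vartheta\rho)^q\int_{4Q}|\nabla\Phi_q(\nabla v)|^q\,dx
 +\int_{4Q}|\Phi_q(\nabla u)-\Phi_q(\nabla v)|^q\,dx\\
 &\lesssim\big(\vartheta^q+\varepsilon+c_\varepsilon L^{-p'}\big)\,e(Q).
\end{align*}
The implicit constant does not depend on $\vartheta$, $\varepsilon$ or $L$.

Since $q>2+\sigma$, we can fix first $\vartheta$, then $\varepsilon$, and then
$L$, such that
\[
 b(\vartheta\rho)\le\tfrac12\vartheta^{2+\sigma}b(\rho)+c\,N\rho^{2+\sigma} .
\]
Moreover, $b(\rho)\lesssim1$ for all $\rho$ by \eqref{eq:norm}. Iteration gives
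$b(\rho)\lesssim N\rho^{2+\sigma}$.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $R\in\cD_r$ be regular and $\rho=2^{-j}\le r/2$. Then
\begin{align}
 r^2\mu(\tfrac52R)&\lesssim\int_{3R}|\nabla u|^p\,dx,\label{eq:reg1}\\
 \sum_{Q\in\cD_\rho,\,Q\subset R}\eta(3Q)&\lesssim
 \Big(\frac\rho r\Big)^3\Big(r^2\mu(\tfrac52R)+r^{p'+1}|Df|(3R)\Big).\label{eq:reg2}
\end{align}
\end{lemma}

\begin{proof}
Apply \eqref{eq:scale} with $a:=\inf_{3R}|\nabla u|$, and drop the tildes. Now
$R$ has side one, $\|f\|_\infty\le1$, and $1\le|\nabla u|\le\frac32$ on $3R$. Each
derivative $w=\partial_ju$ solves
\[
 -\divo(\mathsf B\nabla w)=\partial_jf,\qquad\mathsf B:=D\cA(\nabla u).
\]
The coefficient $\mathsf B$ is bounded and uniformly elliptic. By
Lemma~\ref{lem:holder} it is locally H\"older continuous, with fixed constants.
Lemma~\ref{lem:linear} gives $\|\nabla^2u\|_{L^{2n}(\frac52R)}\lesssim1$. This
proves \eqref{eq:reg1}. By Morrey's embedding, it also bounds $\nabla u$ in
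$C^{0,1/2}(\frac52R)$.

For $|y|\le\frac18$, the difference $\Delta_yw$ solves
\[
 -\divo\big(\mathsf B(\cdot+y)\nabla\Delta_yw\big)
 =\partial_j\Delta_yf+\divo\big((\Delta_y\mathsf B)\nabla w\big)
 \qquad\text{in }\tfrac94R .
\]
Caccioppoli's inequality yields
\[
 \int_{2R}|\Delta_y\nabla w|^2\lesssim
 \int_{\frac94R}|\Delta_y\mathsf B|^2|\nabla w|^2+|\Delta_yf|^2+|\Delta_yw|^2
 \lesssim|y|\,Z,
\]
where $Z:=\mu(\frac52R)+\|f\|_\infty|Df|(3R)$.

Let $\Phi\in\{\mathrm{id},\cA,F\}$ and
$G:=\nabla[\Phi(\nabla u)]=D\Phi(\nabla u)\nabla^2u$. The factor
$D\Phi(\nabla u)$ is bounded in $C^{0,1/2}(\frac52R)$. Hence
$\int_{2R\cap(2R-y)}|\Delta_yG|^2\lesssim|y|Z$ for $|y|\le\frac18$, and trivially
for all other $y$. As $3Q\subset2R$, it follows that
\[
 \sum_Q\int_{3Q}|G-\mean{G}_{3Q}|^2\lesssim\rho Z .
\]
Let $\ell_{\Phi,Q}$ be the affine field with gradient $\mean{G}_{3Q}$ and with
the same mean value on $3Q$ as $\Phi(\nabla u)$. By Poincar\'e's inequality,
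\[
 \sum_Q\int_{3Q}|\Phi(\nabla u)-\ell_{\Phi,Q}|^2\lesssim\rho^3Z .
\]
The field $\ell_{\mathrm{id},Q}$ is the gradient of a quadratic polynomial $\pi$.
It is bounded on $3Q$, since $\rho|\mean{\nabla^2u}_{3Q}|\lesssim1$ by the
divergence theorem.

In \eqref{eq:eta} we use this $\pi$, the fields $X=\ell_{\cA,Q}$ and
$Y=\ell_{F,Q}$, and any value $P$ of $\nabla u$ on $3R$. The last term in
\eqref{eq:eta} vanishes because $R$ is regular. By \eqref{eq:phi} we get
$\sum_Q\eta(3Q)\lesssim\rho^3Z$. In the original variables, the right-hand side is
at most
\[
 (\rho/r)^3\big(r^2\mu(\tfrac52R)+r^3a^{2-p}|Df|(3R)\big).
\]
Since $a^{p-1}\ge r$, we have $r^3a^{2-p}\le r^{p'+1}$. This proves
\eqref{eq:reg2}.
\end{proof}

\begin{theorem}[Regularity]\label{thm:reg}
Let $p>2$, $n\ge2$ and $d\ge1$. There is $\sigma=\sigma(n,p)>0$, with
$\sigma=\frac1{p-1}$ if $n\le3$, such that the following holds. Let $Q_0$ be a
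cube of side $r$, and let $u$ be a local solution in $5Q_0$ with
$f\in BV\cap L^\infty$. Put
\[
 \Lambda:=\mean{|\nabla u|^p}_{5Q_0}^{1/p}+(r\|f\|_\infty)^{1/(p-1)} .
\]
Then, for all $j\ge0$ and $\rho=2^{-j}r$, the dyadic subcubes $Q$ of $Q_0$ with
side $\rho$ satisfy
\begin{equation}\label{eq:main}
 \sum_Q\eta(3Q)\le c\Big(\frac\rho r\Big)^{2+\sigma}
 \Big(r^n\Lambda^p+r^2\Lambda\,|Df|(5Q_0)\Big),\qquad c=c(n,d,p).
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{eq:scale} with $a=\Lambda$, we may assume that $u$ is normalized. We
have to show that $\sum_{Q\in\cD_\rho}\eta(3Q)\lesssim N\rho^{2+\sigma}$. For
$\rho=1$ this follows from Lemma~\ref{lem:eta}(i). Let $\rho\le\frac12$, and
denote the parent of a cube $Q$ by $\hat Q$.

If $\hat Q$ is singular, then Lemma~\ref{lem:eta} and Poincar\'e's inequality
give $\eta(3Q)\le\eta(3\hat Q)\lesssim e(\hat Q)$. By
Proposition~\ref{prop:sing}, these cubes contribute at most $cN\rho^{2+\sigma}$.

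Every other $Q$ lies in a maximal regular cube $R$ of side $t\ge2\rho$. If
$R=Q_0$, then $\mu(\frac52R)\lesssim1$ by \eqref{eq:reg1}. Otherwise $\hat R$ is
singular and $t^2\mu(\frac52R)\lesssim e(\hat R)$. This is immediate if $\hat R$
is low, and it follows from \eqref{eq:reg1} if $\hat R$ is high. By
\eqref{eq:reg2} and Proposition~\ref{prop:sing}, the maximal regular cubes of
side $t$ contribute at most
\[
 c\,(\rho/t)^3\big(Nt^{2+\sigma}+Nt^{p'+1}\big)\lesssim N\rho^3t^{\sigma-1} .
\]
Since $\sigma<1$, the sum over dyadic $t\ge2\rho$ is at most $cN\rho^{2+\sigma}$.
\end{proof}

\begin{corollary}\label{cor:besov}
Let $u$ be a local solution with $f\in BV_{\mathrm{loc}}\cap L^\infty_{\mathrm{loc}}$.
Then $F(\nabla u)\in B^{1+\sigma/2}_{2,\infty,\mathrm{loc}}$ and
$\nabla u\in B^{(2+\sigma)/p}_{p,\infty,\mathrm{loc}}$. In particular,
\eqref{eq:besov} holds for $n\in\{2,3\}$.
\end{corollary}

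\begin{proof}
Second differences annihilate affine fields, and $t^p\lesssim\varphi_a(t)$. Thus,
for $|y|\le\rho/2$,
\[
 \int_Q|\Delta_y^2F(\nabla u)|^2+|\Delta_y^2\nabla u|^p\,dx\lesssim\eta(3Q).
\]
Choose $\rho\sim|y|$ and apply \eqref{eq:main}.
\end{proof}

\section{Error estimates}\label{sec:err}

Now $u\in W^{1,p}_0(\Omega)^d$ is the solution of \eqref{eq:pde}, and
$A:=\cA(\nabla u)$. Constants may also depend on $k$, $\omega_0$, $\alpha$ and
$\Omega$.

The usual change of shift costs the oscillation of $F(\nabla u)$ on each patch,
which limits the order to one. We replace it by the last term in \eqref{eq:eta}.
The consistency error is treated by the averaging and bubble technique of
\cite{Gu}.

\begin{proposition}\label{prop:local}
Let $k\ge2$ and $f\in L^{p'}(\Omega)^d$. Every solution $u_h$ of \eqref{eq:ldg},
and the solution of the conforming method, satisfies
\[
 \|F(\nabla u)-F(L_h)\|_2^2+\alpha\,m_h(u_h)\lesssim
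 \sum_K\Big(\eta(S_K)+h_K^{p'}\int_K|f-\mean{f}_K|^{p'}\,dx\Big).
\]
\end{proposition}

\begin{proof}
For each $K$ fix competitors $P_K,\pi_K,X_K,Y_K$ in \eqref{eq:eta} on $S_K$, and
denote the value of the integral by $\eta_K$. We take the infimum at the end. Put
\[
 a_K:=|P_K|,\qquad D_K:=(|\nabla u-P_K|-\tfrac12a_K)_+,\qquad
 \mathsf e:=\|F(\nabla u)-F(L_h)\|_2^2 .
\]

\emph{Step 1: Interpolation.} Let $v_h:=\Pi_{\mathrm{SZ}}u\in V_h^k$, cf.\
Lemma~\ref{lem:interp}. Since $|\nabla u|\le\frac32a_K+D_K$, \eqref{eq:phi} gives
$\varphi_{|\nabla u|}(t)\lesssim\varphi_{a_K}(t)+D_K^p$. On $K$ we have
$u-v_h=(u-\pi_K)-\Pi_{\mathrm{SZ}}(u-\pi_K)$. So Lemma~\ref{lem:interp}(i),
Jensen's inequality and \eqref{eq:hammer} yield
\[
 \int_K|F(\nabla u)-F(\nabla v_h)|^2\,dx\lesssim\eta_K .
\]

\emph{Step 2: The error equation.} The functional $R(z_h):=(A,\cG z_h)-(f,z_h)$
vanishes on $V_h^k$. Testing \eqref{eq:ldg} with $u_h-v_h$ gives
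\[
 (\cA(L_h)-A,\,L_h-\nabla v_h)+\alpha\,m_h(u_h)\le-R(u_h).
\]
By \eqref{eq:hammer}, Young's inequality with shift $|\nabla u|$, and Step~1,
\begin{equation}\label{eq:err1}
 \mathsf e+\alpha\,m_h(u_h)\lesssim\sum_K\eta_K+|R(u_h)| .
\end{equation}
For the conforming method $R(u_h)=0$, and the proof is complete.

\emph{Step 3: Consistency.} Let $w_h:=u_h-E_hu_h$ and $J_K$ be as in
Lemma~\ref{lem:interp}(ii), and put $X_h:=\Pi_h^1A$. By \eqref{eq:G},
\[
 R(u_h)=R(w_h)=(A-X_h,\cG w_h)-(f+\divo_hX_h,w_h)
 +\sum_{\gamma\not\subset\partial\Omega}\int_\gamma\{w_h\}\cdot\jump{X_h\mathsf n}\,ds .
\]
Put $\Theta_K:=\mean{|A-X_K|}_{S_K}+h_K\mean{|f-\mean{f}_K|}_K$. On $S_K$ we have
$X_h-X_K=\Pi_h^1(A-X_K)$. Therefore $\mean{|A-X_h|}_K\lesssim\Theta_K$, and
$|\jump{X_h\mathsf n}|\lesssim\Theta_K$ on the interior faces of $K$.

If $\beta_K$ is the element bubble, then
$\int_K(f+\divo X_h)\beta_K=\int_K(A-X_h)\nabla\beta_K$. Since $\divo X_h$ is
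constant on $K$, this implies $h_K\mean{|f+\divo X_h|}_K\lesssim\Theta_K$.
Altogether,
\begin{equation}\label{eq:err2}
 |R(u_h)|\lesssim\sum_K|K|\,\Theta_KJ_K
 \le\sum_K|K|\big(\varepsilon\,\varphi_{a_K}(J_K)+c_\varepsilon\,\varphi^*_{a_K}(\Theta_K)\big).
\end{equation}
By Jensen's inequality and \eqref{eq:phi},
\[
 |K|\,\varphi^*_{a_K}(\Theta_K)\lesssim\eta_K+h_K^{p'}\int_K|f-\mean{f}_K|^{p'}\,dx .
\]

\emph{Step 4: The discrete shift.} Let $\gamma$ be a face that meets $K$. If
$b_\gamma\ge a_K/4$, then $\varphi_{a_K}\lesssim\varphi_{b_\gamma}$. Otherwise some
simplex $K'\subset S_K$ adjacent to $\gamma$ has $|\mean{L_h}_{K'}|<a_K/4$. Then
\[
 a_K\le\tfrac14a_K+\mean{|L_h-\nabla u|}_{K'}+\tfrac12a_K+\mean{D_K}_{K'} .
\]
Moreover, $\varphi_{a_K}(t)\lesssim\varphi_{b_\gamma}(t)+a_K^p$. So in both cases
\[
 \varphi_{a_K}(t)\lesssim\varphi_{b_\gamma}(t)
 +\mean{|F(L_h)-F(\nabla u)|^2+D_K^p}_{S_K} .
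\]
With Jensen's inequality on the faces, we obtain
\[
 \sum_K|K|\,\varphi_{a_K}(J_K)\lesssim m_h(u_h)+\mathsf e+\sum_K\eta_K .
\]
Insert this into \eqref{eq:err2} and \eqref{eq:err1}, and choose $\varepsilon$
small.
\end{proof}

Let $\mathcal E$ be the set of vertices of $\Omega$ if $n=2$, and the union of its
closed edges if $n=3$. Put $\dE:=\operatorname{dist}(\cdot,\mathcal E)$.

\begin{theorem}[Convergence order]\label{thm:error}
Let $p>2$, $n\in\{2,3\}$, $k\ge2$, $\alpha>0$, $0<h\le1$ and
$f\in BV(\Omega)^d\cap L^\infty(\Omega)^d$. Assume one of the following.
\begin{itemize}
\item[(a)] $\Omega$ is a rectangular box, and $h_K\le h$ for all $K\in\cT$.
\item[(b)] $\Omega$ is any bounded Lipschitz polytope, and
$h_K\le h\max_K\dE^\nu$ for all $K\in\cT$, with a fixed $\nu\in(\frac p{2p-1},1)$.
\end{itemize}
Then every solution $u_h$ of \eqref{eq:ldg}, and the solution of the conforming
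method, satisfies
\[
 \|\nabla u-L_h\|_p^p+\|F(\nabla u)-F(L_h)\|_2^2+\alpha\,m_h(u_h)
 \le c\,h^{p'+1}\,\|f\|_*^{p'} .
\]
The constant depends only on $p,d,k,\alpha,\omega_0,\nu$ and $\Omega$.
\end{theorem}

\begin{proof}
By homogeneity we may assume $\|f\|_*=1$, so that $\|\nabla u\|_p\lesssim1$. By
\eqref{eq:phi} and \eqref{eq:hammer}, the first term on the left is controlled by
the second. Poincar\'e's inequality in $BV$ gives
\[
 \sum_Kh_K^{p'}\int_K|f-\mean{f}_K|^{p'}\,dx
 \lesssim\sum_Kh_K^{p'+1}|Df|(\operatorname{int}K)\lesssim h^{p'+1} .
\]
By Proposition~\ref{prop:local}, it remains to prove that
$\sum_K\eta(S_K)\lesssim h^{p'+1}$.

We use two observations. First, odd reflection of $u$ and $f$ across a flat part
of $\partial\Omega$ produces a local solution. It adds to $|Df|$ a surface measure
of density at most $c\|f\|_\infty$. Second, a patch of diameter at most $\rho$ that
meets a dyadic cube $Q$ of side $\rho$ lies in $3Q$. Here
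Theorem~\ref{thm:reg} holds with $2+\sigma=p'+1$.

(a) Repeated reflection extends $u$ to a periodic local solution on $\R^n$. Cover
$\overline\Omega$ by finitely many unit cubes, and apply \eqref{eq:main} with
$\rho\sim h$ and Lemma~\ref{lem:eta}(ii). If $h\sim1$, Lemma~\ref{lem:eta}(i)
suffices.

(b) The assumption on $\nu$ means that $\beta:=(p'+1)(1-\nu)<1$. Let
$r_0:=(C_1h)^{1/(1-\nu)}$, with a large constant $C_1$.

If $\max_K\dE\le r_0$, then $S_K\subset\{\dE\le cr_0\}$. By
Lemma~\ref{lem:eta}(i) and Lemma~\ref{lem:strip}, these simplices contribute at
most $cr_0\lesssim h^{p'+1}$.

All other simplices satisfy $h_K\le C_1^{-1}\max_K\dE$. Take a Whitney
decomposition of $\R^n\setminus\mathcal E$ into cubes $W$ of side
$r_W\sim c_0\dE$, and keep the cubes that meet $\overline\Omega$. For
$c_0=c_0(\Omega)$ small, each $5W$ lies in a ball $B_W$ with the following
properties. Its center is in $\overline\Omega$, its radius is comparable to $r_W$,
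and it meets at most one facet of $\Omega$ and does not meet $\mathcal E$. These
balls have bounded overlap. After a reflection if necessary, $u$ is a local
solution in $B_W$.

If one of the remaining simplices $K$ meets $W$, then
$\operatorname{diam}S_K\lesssim hr_W^\nu$. For $C_1$ large, also
$\operatorname{diam}S_K\le r_W$. We apply \eqref{eq:main} on $W$ with
$\rho\lesssim hr_W^\nu$. Denote the corresponding $\Lambda$ by $\Lambda_W$. The
surface measure created by the reflection contributes
$r_W^{n+1}\Lambda_W\|f\|_\infty\le r_W^n\Lambda_W^p$. Hence these simplices
contribute at most
\[
 c\,h^{p'+1}\sum_Wr_W^{-\beta}\Big(\int_{B_W\cap\Omega}(|\nabla u|^p+1)\,dx
 +r_W^2\Lambda_W\,|Df|(B_W\cap\Omega)\Big).
\]
Since $\beta<1$, Lemma~\ref{lem:strip} gives
$\int_\Omega\dE^{-\beta}(|\nabla u|^p+1)\,dx\lesssim1$. The same lemma gives
$\Lambda_W\lesssim r_W^{(1-n)/p}\lesssim r_W^{-1}$, so that
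$r_W^{2-\beta}\Lambda_W\lesssim1$. Thus the sum is bounded by a constant.
\end{proof}

\begin{remark}
Since $p>2$, we have $\frac p{2p-1}<\frac23$. For
$\nu\in(\frac p{2p-1},\frac2n)$ there are meshes as in (b) with $O(h^{-n})$
elements. Indeed, starting from an admissible initial mesh, bisect every simplex
that violates the condition. Such a simplex of size $\ell$ lies in
$\{\dE<(\ell/h)^{1/\nu}\}$, and it has $\ell\gtrsim h^{1/(1-\nu)}$. There are at most
$c\,\ell^{-n}\min\{1,(\ell/h)^{2/\nu}\}$ of them. The sum over dyadic $\ell$ is
$O(h^{-n})$, and the conforming closure preserves this bound (cf.~\cite{St}). In
terms of the number of elements, the natural distance therefore decays like
$(\#\cT)^{-s_p/n}$ on every Lipschitz polygon or polyhedron.
\end{remark}

\begin{remark}
The error estimate of \cite{KR} applies to all balanced N-functions. It assumes
$F(\nabla u)\in W^{1,2}(\Omega)$ and yields order one for every $k$.
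Theorem~\ref{thm:error} is restricted to the degenerate $p$-Laplace system with
homogeneous Dirichlet data. It assumes nothing about $u$ and yields the order
$s_p\in(1,\frac32)$. In $W^{1,p}$, it improves the order $\frac2p$, which follows
from natural regularity, to $\frac1p+\frac1{p-1}$.
\end{remark}

\section{Optimality}\label{sec:sharp}

The next result shows that neither smoother data, nor a higher degree, nor another
piecewise polynomial method can improve the order on such meshes.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $p>2$, $n\ge2$, $d\ge1$, and let $\Omega$ be a bounded Lipschitz polytope.
There are $f\in C_c^\infty(\Omega)^d$ and an open set $U\Subset\Omega$ such that
the solution $u$ of \eqref{eq:pde} has the following properties.
\begin{itemize}
\item[(i)] Let $k\ge0$, and let $c_1h\le h_K\le h$ for all simplices that meet $U$.
If $h$ is small, then every $X_h\in X_h^k$ satisfies
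\[
 \|F(\nabla u)-F(X_h)\|_2^2\gtrsim\|\nabla u-X_h\|_p^p\gtrsim h^{p'+1} .
\]
The constants depend on $u$, $k$, $c_1$ and $\omega_0$, but not on $h$.
\item[(ii)] Neither smoothness exponent in \eqref{eq:besov} can be increased.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume that the closed ball $\overline{B_{2R}(0)}$ lies in $\Omega$. Choose
$\psi\in C_c^\infty(0,2R)$ with $\psi(r)=r-R$ near $R$, and put
\[
 u(x):=-e_1\int_{|x|}^\infty|\psi(r)|^{p'-2}\psi(r)\,dr .
\]
Then $u\in W^{1,p}_0(\Omega)^d$, and $\cA(\nabla u)=\psi(|x|)\,e_1\otimes x/|x|$ is
smooth with compact support. So $f:=-\divo\cA(\nabla u)\in C_c^\infty(\Omega)^d$.
Let $U$ be a thin shell around $\{|x|=R\}$. For small $t:=|x|-R>0$, the radial
derivative of $u^1$ equals $t^{1/(p-1)}$.

(i) At least $ch^{1-n}$ simplices meet the shell $\{2h<t<3h\}$. Each of them lies
in $\{h<t<4h\}$ and contains a ball of radius $ch$. The rays from the origin that
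cut this ball in a segment of length at least $ch$ fill a solid angle of size at
least $ch^{n-1}$. On each such segment, the radial component of the first row of
$X_h$ is a polynomial in $t$ of degree at most $k$.

Since $0<\frac1{p-1}<1$, the function $t^{1/(p-1)}$ is not a polynomial on any
interval. Scaling and compactness give
\[
 \inf_{\deg\pi\le k}\int_I|t^{1/(p-1)}-\pi(t)|^p\,dt\gtrsim h^{p'+1}
 \qquad\text{for }I\subset[h,4h],\ |I|\ge ch .
\]
So each of these simplices contributes at least $ch^{p'+n}$, which proves (i).

(ii) A function in $B^s_{r,\infty,\mathrm{loc}}$ with $s<2$ can be approximated
locally in $L^r$, with order $h^s$, by piecewise affine functions on uniform
meshes. Thus the proof of (i) gives the claim for $\nabla u$. The same argument
applies to $F(\nabla u)$ in $L^2$, because the radial component of its first row is
$t^{p'/2}$ and $\frac12<\frac{p'}2<1$.
\end{proof}

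\appendix
\section{Auxiliary results}\label{sec:app}

The first lemma is due to Uhlenbeck \cite{Uh} for $f=0$. The case of bounded $f$
follows from the Campanato estimates in \cite{DKS,BCDKS}, after writing $f$ as the
divergence of a H\"older continuous field.

\begin{lemma}\label{lem:holder}
There is $\beta_0=\beta_0(n,d,p)>0$ such that every local solution in a cube $Q$ of
side $r$, with $f\in L^\infty$, satisfies for all $t<1$
\[
 \sup_{tQ}|\nabla u|+r^{\beta_0}[\nabla u]_{C^{0,\beta_0}(tQ)}
 \le c_t\Big(\mean{|\nabla u|^p}_Q^{1/p}+(r\|f\|_\infty)^{1/(p-1)}\Big).
\]
\end{lemma}

\begin{lemma}[cf.~{\cite[Chapter 7]{GM}}]\label{lem:linear}
Let $w\in W^{1,2}(U)^d$ solve $\divo(\mathsf B\nabla w)=\divo G$, where $\mathsf B$
is H\"older continuous and $\mathsf B\Xi:\Xi\ge|\Xi|^2$. Then, for $2\le t<\infty$
and $U'\Subset U$,
\[
 \|\nabla w\|_{L^t(U')}\le c\,\big(\|w\|_{L^2(U)}+\|G\|_{L^t(U)}\big).
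\]
The constant depends on $\mathsf B$ only through its H\"older norm and exponent.
\end{lemma}

The next bound is a consequence of Burkholder's inequality. It goes back to
\cite{NV}. For this form see \cite[Section 2]{Hy}, which is restated in
\cite[Lemma 2.2]{ISSV}.

\begin{lemma}\label{lem:heat}
Let $\mathbb E,\mathbb S$ be finite-dimensional Hilbert spaces, and let
$\mathcal M\colon\mathbb E^n\to\mathbb S^n$ be linear. Let $T$ be the operator with
\[
 \int_{\R^n}TG\cdot H\,dx=\int_0^\infty\!\!\int_{\R^n}
 \mathcal M\big(\nabla e^{t\Delta/2}G\big)\cdot\nabla e^{t\Delta/2}H\,dx\,dt ,
\]
that is, the multiplier with symbol
$G\mapsto|\xi|^{-2}\sum_r\xi_r\,\mathcal M(\xi_1G,\dots,\xi_nG)_r$. Then
$\|T\|_{L^q\to L^q}\le(q-1)\|\mathcal M\|$ for $2\le q<\infty$.
\end{lemma}

\begin{lemma}[cf.~\cite{SZ,KP}]\label{lem:interp}
\begin{itemize}
\item[(i)] The Scott--Zhang operator $\Pi_{\mathrm{SZ}}$ of degree $k$ reproduces
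polynomials of degree at most $k$, maps $W^{1,p}_0(\Omega)^d$ to $V_h^k$, and
satisfies $\sup_K|\nabla\Pi_{\mathrm{SZ}}w|\lesssim\mean{|\nabla w|}_{S_K}$.
\item[(ii)] Let $E_h\colon U_h^k\to V_h^k$ be the nodal averaging operator, and let
$w_h:=u_h-E_hu_h$. Then
\[
 \sup_K\big(h_K^{-1}|w_h|+|\cG w_h|\big)\lesssim J_K
 :=\max_{\gamma\cap K\ne\emptyset}h_\gamma^{-1}\mean{|\jump{u_h\otimes\mathsf n}|}_\gamma .
\]
\end{itemize}
\end{lemma}

The last lemma follows from Savar\'e's translation argument \cite{Sav}. We include
the short proof.

\begin{lemma}\label{lem:strip}
Let $u$ solve \eqref{eq:pde} with $\|f\|_\infty\le1$. Then, for all $t>0$,
\[
 \int_{\{\operatorname{dist}(\cdot,\partial\Omega)<t\}}|\nabla u|^p\,dx\lesssim t .
\]
\end{lemma}

\begin{proof}
It suffices to consider small $t$. Let $\zeta\ge0$ be a cut-off function in a chart
in which $\Omega$ lies above a Lipschitz graph in the direction $e$. Extend $u$ by
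zero, and put $u_t:=u(\cdot-te)$. Then $\zeta(u_t-u)\in W^{1,p}_0(\Omega)^d$. The
function
\[
 D:=\tfrac1p|\nabla u_t|^p-\tfrac1p|\nabla u|^p-\cA(\nabla u):\nabla(u_t-u)
\]
is non-negative by convexity. It equals $\frac1{p'}|\nabla u|^p$ on
$\Omega\setminus(\Omega+te)$, and within the chart this set contains a boundary strip
of width $ct$. By the equation,
\[
 \int\zeta D=\frac1p\int(\Delta_{te}\zeta)\,|\nabla u|^p-\int\zeta f\cdot(u_t-u)
 +\int\cA(\nabla u):\big((u_t-u)\otimes\nabla\zeta\big).
\]
The right-hand side is $O(t)$, because $\|u_t-u\|_p\le t\|\nabla u\|_p$. Finitely many
charts cover $\partial\Omega$.
\end{proof}

\end{document}
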